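\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}{Problem}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{The second eigenvalue of all-to-all random quantum circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\flushleft\large\bf Abstract}
An all-to-all random quantum circuit on $n$ sites of dimension $q$ applies, at each step, a random gate to a random pair of sites. Let $\Delta_{n,t}$ be the spectral gap of its $t$-th moment operator. For Haar random gates we prove that $\Delta_{n,t}=\Delta_{n,2}$ for every $t\geq 2$, once $n$ exceeds a threshold that depends only on $q$. This determines the second eigenvalue at all orders simultaneously. In particular, the mean-field value $6/(5n)$ of Brown and Viola for qubits is asymptotically correct uniformly in $t$. The same equality holds for every symmetric, locally invariant distribution of entangling two-qubit gates, such as CNOT or iSWAP surrounded by random one-qubit gates. For every symmetric gate distribution with a density, the gap is attained at a bounded order when $n$ is large (see Theorem \ref{main}).

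\begin{flushleft}
\textbf{Keywords:} The second eigenvalue; Random quantum circuit; Unitary group.

\textbf{AMS Classification:} 60B15, 81P68, 05C50
\end{flushleft}

\section{Introduction}\label{s-1}

Fix $q\geq 2$. Let $H=(\C^q)^{\otimes n}$, whose factors are called \emph{sites}, and let $\Gamma=\U(H)$. For $S\subseteq[n]=\{1,\ldots,n\}$, let $\Gamma_S$ be the subgroup of unitaries acting only on the sites in $S$. Denote by $F$ the swap on $\C^q\otimes\C^q$. A \emph{gate distribution} is a Borel probability measure $\mu$ on $\U(\C^q\otimes\C^q)$ that is invariant under $U\mapsto U^{-1}$ and $U\mapsto FUF$. The second condition only says that the two sites are taken in random order. The \emph{all-to-all random circuit} is the random walk on $\Gamma$ which picks a uniform pair of sites and applies to it a gate with law $\mu$.

Let $\Ad$ be the conjugation action of $\Gamma$ on $\End(H)$. The \emph{$t$-th moment operator} is the expectation of $\Ad^{\otimes t}$ over one step of the walk. It is self-adjoint and fixes the $\Gamma$-invariant vectors. Its largest eigenvalue on the orthogonal complement of these vectors is the \emph{second eigenvalue}, written $1-\Delta_{n,t}$. The \emph{spectral gap} $\Delta_{n,t}$ governs the convergence of the circuit to a unitary $t$-design \cite{BHH,HL}. It is nonincreasing in $t$, and we put $\Delta_n=\inf_t\Delta_{n,t}$.

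For some random walks on groups, one small representation already contains the second eigenvalue. For transpositions in the symmetric group this is Aldous' conjecture, proved by Caputo, Liggett and Richthammer \cite{CLR}. For Kac's walk on the orthogonal group it is a theorem of Maslen \cite{Maslen}. The corresponding conjecture for random circuits is that the gap is attained at a bounded order $t$; see the discussion by Baer and Haah \cite{BH}, who refer to \cite{Chen,HLT}. For all-to-all circuits the evidence goes back to 2010. Brown and Viola \cite{BV} found by a mean-field expansion, with $t\geq2$ fixed and $n\to\infty$, that for locally invariant two-qubit gates the leading term of $\Delta_{n,t}$ does not depend on $t$. For Haar gates it is $6/(5n)$. An expansion at fixed $t$ does not control $\Delta_n$.

The order $t=2$ reduces to a classical Markov chain and is well understood \cite{HL,LZ,MH,Zn}. For larger $t$ there is a long sequence of lower bounds for Haar gates. Brand\~ao, Harrow and Horodecki \cite{BHH} obtained a bound that is inverse polynomial in $n$ and $t$. Haferkamp and Hunter-Jones \cite{HH} improved the dependence on $n$ to $1/(n\log n)$. For qubits, Chen et al.\ \cite{Chen} proved $\Delta_{n,t}=\Omega(n^{-3})$ for $t=O(2^{n/2})$, and Baer and Haah \cite{BH} recently proved $\Delta_n=\Omega(1/n)$, which is the correct order. Dong and Fan \cite{DF} have since announced improved bounds for circuits and the exact gap of the related random Pauli rotation. For one-dimensional circuits, see \cite{ABC,Den}. As far as we know, neither $\Delta_n$ nor its leading constant has been determined for large $n$.

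We consider two classes of gate distributions. Let $K=\{u\otimes u'\mid u,u'\in\U(q)\}$, and call a gate \emph{entangling} if it is not in $K\cup KF$. We say that $\mu$ is \emph{admissible} if one of the following holds:
\begin{itemize}
\item[(D)] $\mu$ has a density with respect to Haar measure;
\item[(L)] $\mu$ is \emph{locally invariant}, that is, invariant under left and right multiplication by $K$, and $\mu$-almost every gate is entangling.
\end{itemize}
Let $\s$ be the space of traceless complex $q\times q$ matrices. For a gate $U$, define contractions $\Phi_U,\Psi_U:\s\to\s$ by the partial traces
$$\Phi_U(X)=q^{-1}\tr_2\big(U(X\otimes I)U^*\big),\qquad \Psi_U(X)=q^{-1}\tr_1\big(U(X\otimes I)U^*\big),$$
and put
\begin{equation}\label{theta}
\theta=\frac{\E_\mu\big(\|\Phi_U\|_\HS^2+\|\Psi_U\|_\HS^2\big)}{q^2-1},\qquad \gamma=1-\theta .
\end{equation}
Thus $\gamma$ is the mean proportion of a one-site observable that a gate spreads over both sites.

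In this paper we prove the bounded-order conjecture for all-to-all circuits on sufficiently many sites, for every admissible $\mu$ with $\theta>0$. The condition $\theta>0$ is automatic for qubits and in case (D). In case (L) the second moment suffices: there is $n_0=n_0(\mu)$ such that
$$\Delta_{n,t}=\Delta_{n,2}=\frac{2\gamma+o(1)}{n}\qquad\text{for all } n\geq n_0 \text{ and all } t\geq 2$$
(see Theorem \ref{main}). For Haar gates the common value is read off from an explicit tridiagonal matrix (Corollary \ref{haar}). We do not compute $n_0$, and we make no claim for $n<n_0$.

The method comes from the work of Huang, Huang and Cioab\u{a} \cite{HHC} on Cayley graphs of highly transitive groups, which extends an argument of Chung and Tobin \cite{CT}. There, an eigenvector either comes from the quotient by a point stabilizer or sums to zero on all cosets of all point stabilizers. In the second case its eigenvalue is bounded through smaller Cayley graphs, which gives a recursion. We replace the point stabilizers by the groups $\Gamma_{[n]\setminus\{i\}}$ and show that the zero-sum vectors gain a constant factor in the recursion (Section \ref{s-3}). The new difficulty is that the quotient now involves infinitely many irreducible representations. We control them by a bound on the angle between two subspaces that is uniform over all representations (Section \ref{s-2}), and by a strict tensor inequality that singles out $t=2$ (Section \ref{s-4}).

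\section{Main tools}\label{s-2}

All representations are finite-dimensional and unitary. A representation of $\U(d)$ is \emph{balanced} if the scalar matrices act trivially. If $\rho$ is balanced and irreducible with highest weight $\lambda_1\geq\cdots\geq\lambda_d$, then $\sum_i\lambda_i=0$, and we call $\deg\rho=\sum_i\max\{\lambda_i,0\}$ its \emph{degree}. The irreducible constituents of $\Ad^{\otimes t}$ are exactly the balanced irreducible representations of degree at most $t$.

We write $d\rho$ for the complex-linear differential of a representation $\rho$, and $V_\rho$ for its space. Let $Y$ run over a basis of the Hermitian matrices that is orthonormal for $\tr(XY)$. If $\rho$ is irreducible, the Casimir operator $\sum_Yd\rho(Y)^2$ is the scalar
$c(\rho)=\sum_i\lambda_i^2+\sum_{i<j}(\lambda_i-\lambda_j)$.
Keeping only the pairs with $\lambda_i>0\geq\lambda_j$, we get
\begin{equation}\label{casimir}
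c(\rho)\geq d\cdot\deg\rho\qquad\text{for balanced irreducible }\rho .
\end{equation}

Normalized Schur polynomials are Lorentzian \cite[Theorem 3]{HMMS}. The property of having a Lorentzian normalization is preserved when two variables are identified, and in two variables it means that the coefficients are log-concave with no internal zeros \cite[Section 4]{BLP}. These results give the following lemma.

\begin{lem}[Huh et al.\ \cite{HMMS}; Br\"and\'en, Leake and Pak \cite{BLP}]\label{logconcave}
For every Schur polynomial $s_\lambda$, the coefficients of $s_\lambda(x,\ldots,x,y,\ldots,y)$ form a log-concave sequence with no internal zeros.
\end{lem}

\begin{lem}\label{anti}
Let $\nu$ be an irreducible representation of $\U(d)$, and let $Z$ be an orthogonal projection of $\C^d$. Let $N$ be a uniformly chosen eigenvalue of $d\nu(Z)$, counted with multiplicity. Then $N$ is an integer, and $\Pr(N=j)\sqrt{\mathrm{Var}\,N}\leq 26$ for every $j$.
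\end{lem}
\begin{proof}
Twisting $\nu$ by a power of the determinant shifts $N$ by an integer. So we may assume that the character of $\nu$ is a Schur polynomial, and then the law of $N$ is log-concave by Lemma \ref{logconcave}. Let $p=\Pr(N=j_0)$ be its largest mass, and put $\ell=\lceil 2/p\rceil\leq 3/p$. Unimodality gives $\Pr(N=j_0\pm\ell)\leq 1/(\ell+1)\leq p/2$. By log-concavity, $\Pr(N=j)\leq 2^{-k}p$ whenever $|j-j_0|\geq k\ell$. Hence
$$\mathrm{Var}\,N\leq 2p\ell^3\sum_{k\geq0}(k+1)^22^{-k}=24p\ell^3\leq 648/p^2,$$
and the result follows.
\end{proof}

\begin{lem}\label{fraction}
Let $\nu$ be a nontrivial irreducible representation of $\U(\C^b\otimes\C^{b'})$, where $b\geq3$. Then the vectors fixed by $\U(b)\otimes I$ form a space of dimension at most $2\dim\nu/(b^2+1)$.
\end{lem}
\begin{proof}
Let $m_0$ and $m_1$ be the multiplicities of the trivial representation and of $\mathfrak{sl}_b$ in the restriction of $\nu$ to $\U(b)$. Choose two matrices $Y_1,Y_2$ that generate the algebra $\Mat_{b'}$. A fixed vector $x$ gives two $\U(b)$-equivariant maps $\mathfrak{sl}_b\to V_\nu$, namely $X\mapsto d\nu(X\otimes Y_i)x$ for $i=1,2$.

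Suppose that both maps vanish. The space $\mathcal A=\{Y\mid d\nu(\mathfrak{sl}_b\otimes Y)x=0\}$ contains $I$, $Y_1$ and $Y_2$. It is closed under products, because $[E_{12}\otimes Y,E_{23}\otimes Y']=E_{13}\otimes YY'$ and the unitary conjugates of $E_{13}$ span $\mathfrak{sl}_b$. So $\mathcal A=\Mat_{b'}$. The identity $[X\otimes Y,X\otimes Y']=X^2\otimes[Y,Y']$ now shows that $I\otimes\mathfrak{sl}_{b'}$ annihilates $x$. The scalars do too, as they lie in $\mathfrak{gl}_b\otimes I$. Thus the whole group fixes $x$, and so $x=0$.

It follows that $m_0\leq2m_1$. Therefore $\dim\nu\geq m_0+(b^2-1)m_1\geq m_0(b^2+1)/2$.
\end{proof}

For a unit vector $z\in\C^q$, define a homomorphism $h_z:\U(D)\to\U(\C^q\otimes\C^D)$ by
$$h_z(u)=zz^*\otimes u+(I-zz^*)\otimes I .$$
The main result of this section converts dimension counts such as the two above into operator norm bounds. Casimir operators were used for spectral gaps, in a different way, in \cite{HLT,Maslen}.

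\begin{thm}\label{angle}
Let $\rho$ be a nontrivial irreducible representation of $\U(\C^q\otimes\C^D)$, and let $Q$ be the orthogonal projection onto the vectors fixed by $I\otimes\U(D)$. For each irreducible representation $\nu$ of $\U(D)$, let $\Pi_\nu$ be an orthogonal projection on $V_\nu$, and put $p_\nu=\tr\Pi_\nu/\dim\nu$. Let $\Pi^z$ be the operator on $V_\rho$ that acts as $\Pi_\nu\otimes I$ on the $\nu$-isotypic component of $\rho\circ h_z$, for each $\nu$. If $R$ is an orthogonal projection with $R\leq\Pi^z$ for all unit vectors $z$, then
$$\|RQ\|^2\leq\frac{q(q+1)}{c(\rho)}\,\max\{p_\nu c(\nu)\mid c(\nu)\leq c(\rho)\}.$$
\end{thm}
\begin{proof}
We may assume that $s=\|RQ\|>0$. Choose unit vectors $v=Qv$ and $w=Rw$ with $Qw=sv$. Fix $z$, and let $C_\nu$ be the isotypic projections of $\rho\circ h_z$. The operators $C_\nu$ and $\Pi^z$ lie in the algebra spanned by $\rho(h_z(\U(D)))$. On this algebra, conjugation by $\rho(I\otimes u)$ agrees with conjugation by $\rho(h_z(u))$. Hence $C_\nu$ commutes with $Q$. Averaging over $u$ and using Schur's lemma, we also get $Q\Pi^zC_\nu Q=p_\nu C_\nu Q$, so $\|Q\Pi^zC_\nu\|^2\leq p_\nu$. Since $\Pi^zw=w$, we have $sC_\nu v=Q\Pi^zC_\nu w$, and therefore
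\begin{equation}\label{component}
s^2\|C_\nu v\|^2\leq p_\nu\|C_\nu w\|^2 .
\end{equation}

Let $Y$ run over an orthonormal Hermitian basis of $\Mat_D$, and put
$$\Omega_z=\sum_Yd\rho(zz^*\otimes Y)^2=\sum_\nu c(\nu)C_\nu .$$
The matrices $zz^*\otimes Y$ are orthonormal, so $\Omega_z\leq c(\rho)I$. Thus $c(\nu)\leq c(\rho)$ whenever $C_\nu\neq0$. Multiplying (\ref{component}) by $c(\nu)$ and summing gives
\begin{equation}\label{omega}
s^2\ip{v}{\Omega_zv}\leq\max\{p_\nu c(\nu)\mid c(\nu)\leq c(\rho)\}.
\end{equation}

On the Hermitian $q\times q$ matrices, the quadratic form $X\mapsto\sum_Y\|d\rho(X\otimes Y)v\|^2$ is positive semidefinite and has trace $c(\rho)$. Its value at $zz^*$ is $\ip{v}{\Omega_zv}$. For a uniform unit vector $z$,
$$\E\,\big(\tr(zz^*X)\big)^2=\frac{\tr X^2+(\tr X)^2}{q(q+1)}\geq\frac{\tr X^2}{q(q+1)} .$$
So the second moment matrix of $zz^*$ is at least $I/(q(q+1))$, and hence $\E\ip{v}{\Omega_zv}\geq c(\rho)/(q(q+1))$. Averaging (\ref{omega}) over $z$ completes the proof.
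\end{proof}

In a representation of $\Gamma$, let $P_S$ be the orthogonal projection onto the vectors fixed by $\Gamma_S$. We write $Q_T=P_{[n]\setminus T}$ and $Q_i=Q_{\{i\}}$. Bounds of the following kind that depend on the order $t$ appear in \cite{BHH,HH}.

\begin{cor}\label{overlap}
In every balanced representation of $\Gamma$, if $|S\cap T|\geq2$ then
$$\|P_SP_T-P_{S\cup T}\|\leq4q^{1-|S\cap T|}\leq 8\cdot2^{-|S\cap T|}.$$
\end{cor}
\begin{proof}
First suppose that $S\setminus T$ is a single site. It suffices to bound $\|P_SP_T\|$ in a nontrivial irreducible representation of $\Gamma_{S\cup T}$. Apply Theorem \ref{angle} with this site as $\C^q$, with $Q=P_T$ and $R=P_S$, and with $\Pi_\nu$ the projection onto the vectors fixed by $\Gamma_{S\cap T}$. We have $R\leq\Pi^z$ because $h_z(\Gamma_{S\cap T})\subseteq\Gamma_S$. The trivial representation has $c(\nu)=0$, so Lemma \ref{fraction} with $b=q^{|S\cap T|}$ gives
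$$\|P_SP_T\|^2\leq 2q(q+1)/b^2\leq(2q/b)^2 .$$

In general, write $S\setminus T=\{i_1,\ldots,i_m\}$, $S_j=(S\cap T)\cup\{i_1,\ldots,i_j\}$ and $T_j=T\cup S_j$. Then
$$P_SP_T-P_{S\cup T}=\sum_{j=1}^mP_S\big(P_{S_j}P_{T_{j-1}}-P_{T_j}\big).$$
By the first case, the $j$-th term has norm at most $2q^{1-|S\cap T|}q^{-(j-1)}$. Summing over $j$ proves the result.
\end{proof}

\begin{cor}\label{high}
Let $n\geq2$, and let $\rho$ be a balanced irreducible representation of $\Gamma$ of degree $r\geq1$. Let $R_k$ be the projection onto the sum of the $\Gamma_{\{1,2\}}$-isotypic components of degree at most $k$. Then
$$\|R_kQ_1\|^2\leq q(q+1)\,\frac{37(2k+1)+k^2}{\sqrt r}.$$
\end{cor}
\begin{proof}
Take site $1$ as $\C^q$ and put $D=q^{n-1}$. Let $Z\in\Mat_D$ act as a rank one projection on site $2$ and as the identity on the later sites. Both $zz^*\otimes Z$ and $zz^*\otimes I$ are projections acting only on sites $1$ and $2$. Their images under $d\rho$ therefore commute with $R_k$ and have eigenvalues in $[-k,k]$ on its range. If the scalar $d\nu(I)$ lies in $[-k,k]$, let $\Pi_\nu$ be the spectral projection of $d\nu(Z)$ for $[-k,k]$. Otherwise let $\Pi_\nu=0$. Then $R_k\leq\Pi^z$ for all $z$.

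Suppose that $\Pi_\nu\neq0$ and $c(\nu)\leq c(\rho)$. Write $c(\nu)=c_0+d\nu(I)^2/D$, where $c_0$ is the contribution of the traceless matrices. An invariant quadratic form on the traceless Hermitian matrices is a multiple of $\tr X^2$. So the variable $N$ of Lemma \ref{anti} satisfies
$$\mathrm{Var}\,N=\frac{c_0\tr\big((Z-I/q)^2\big)}{D^2-1}=\frac{c_0D(q-1)}{q^2(D^2-1)}\geq\frac{c_0}{2qD}.$$
That lemma gives $p_\nu\sqrt{c_0}\leq26(2k+1)\sqrt{2qD}$, and hence
$$p_\nu c(\nu)\leq37(2k+1)\sqrt{qD\,c(\rho)}+k^2 .$$
Since $c(\rho)\geq qDr$ by (\ref{casimir}), the result follows from Theorem \ref{angle}.
\end{proof}

\section{All-to-all circuits}\label{s-3}

From now on $\mu$ is a fixed admissible gate distribution, and all representations of $\Gamma$ are balanced. For a representation $\sigma$ of $\U(q^2)$, put $\sigma(\mu)=\E_\mu\sigma(U)$. In a representation of $\Gamma$, let $M_e$ be this average for the gate placed on the pair of sites $e$. It is a self-adjoint contraction.

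We use two standard facts (cf.\ \cite{BB}). If the Lie algebras of closed connected subgroups $K_1,\ldots,K_s$ generate the Lie algebra of a compact connected Lie group $G$, then $G=(K_1\cdots K_s)^\ell$ for some $\ell$. Also, the Lie algebras of the groups $\Gamma_e$ with $|e|=2$ generate that of $\Gamma$.

\begin{lem}\label{gate}
We have $\|\sigma(\mu)\|<1$ for every nontrivial irreducible representation $\sigma$ of $\U(q^2)$. For each $\varepsilon>0$, only finitely many irreducible $\sigma$ satisfy $\|\sigma(\mu)\|>\varepsilon$. Moreover, $\Delta_n>0$ for every $n\geq2$.
\end{lem}
\begin{proof}
In case (D), the second assertion is the Riemann--Lebesgue lemma. Suppose that $\sigma(\mu)x=\pm x$ with $x\neq0$. Then the closed subgroup $\{U\mid\sigma(U)x\in\{x,-x\}\}$ has full $\mu$-measure, hence positive Haar measure. By connectedness it is the whole group and fixes $x$, so $\sigma$ is trivial.

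In case (L), let $U$ be entangling. The quotient of $\mathfrak{gl}_{q^2}$ by the complexified Lie algebra of $K$ is the irreducible $K$-module $\s\otimes\s$, so this Lie algebra is maximal. A unitary that normalizes it preserves or exchanges $\Mat_q\otimes I$ and $I\otimes\Mat_q$, and hence lies in $K\cup KF$. Thus the Lie algebras of $K$ and $UKU^*$ generate $\mathfrak u(q^2)$, and the multiplication map $(K\times UKU^*)^\ell\to\U(q^2)$ is onto for some $\ell$. By Sard's theorem and analyticity it is a submersion almost everywhere. So it carries Haar measure to a measure with a density.

Let $P$ and $P'$ be the projections of $V_\sigma$ onto the vectors fixed by $K$ and by $UKU^*$. The Riemann--Lebesgue lemma gives $\|PP'\|^{2\ell}\leq\|(PP')^\ell\|\to0$ as $\sigma$ leaves every finite set. Also $\|PP'\|<1$ for nontrivial $\sigma$, since no nonzero vector is fixed by both groups. Now $\|P\sigma(U)P\|=\|PP'\|$ and $\sigma(\mu)=\E_\mu P\sigma(U)P$. This proves the first assertion, and the second follows by dominated convergence.

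In both cases there is $\delta>0$ such that $\|\sigma(\mu)\|\leq1-\delta$ for all nontrivial irreducible $\sigma$. Hence $I-M_e\geq\delta(I-P_e)$. Every $h\in\Gamma$ is a product of at most $\ell_n$ two-site gates, for some $\ell_n$. For a unit vector $v$ in a nontrivial irreducible representation $\rho$, this gives $\|\rho(h)v-v\|\leq2\ell_n\max_e\|(I-P_e)v\|$. The Haar average of $\rho(h)v$ is zero, so the maximum is at least $1/(2\ell_n)$. Therefore $\Delta_n>0$.
\end{proof}

It is convenient to rescale. Put
$$L=\frac1{n-1}\sum_{|e|=2}(I-M_e),\qquad g_n=\frac n2\,\Delta_n ,$$
and let $g(\rho)$ be the least eigenvalue of $L$ on $V_\rho$. Then $g_n$ is the infimum of $g(\rho)$ over the nontrivial irreducible $\rho$, and $n\Delta_{n,t}/2$ is the minimum over those of degree at most $t$.

If $|T|=m\leq n-2$, the gates avoiding $T$ form the all-to-all circuit on $n-m$ sites. So the average of $I-M_e$ over these pairs is at least $\Delta_{n-m}(I-Q_T)$. Averaging over a uniform $m$-subset $T$, we obtain for every unit vector $v$
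\begin{equation}\label{recursion}
\ip{v}{Lv}\geq\frac{n}{n-m}\,g_{n-m}\big(1-\E_{|T|=m}\|Q_Tv\|^2\big).
\end{equation}
The case $m=1$ is the recursion of Haferkamp and Hunter-Jones \cite{HH}.

In a nontrivial irreducible representation we have $Q_\emptyset=0$. For $n\geq4$ and $i\neq j$, Corollary \ref{overlap} then gives $\|Q_iQ_j\|\leq32\cdot2^{-n}$. Consequently
\begin{equation}\label{gram}
\Big|\,\Big\|\sum_iu_i\Big\|^2-\sum_i\|u_i\|^2\Big|\leq32n2^{-n}\sum_i\|u_i\|^2\qquad\text{whenever }u_i=Q_iu_i\text{ for all }i.
\end{equation}

\begin{lem}\label{limit}
The sequence $g_n$ converges to a limit $g$ with $0<g\leq\gamma$. Furthermore, $n\Delta_{n,2}/2\leq\gamma+o(1)$.
\end{lem}
\begin{proof}
Give $\End(H)$ the Hilbert--Schmidt inner product normalized by $\|I\|=1$. Let $X_a^{(i)}$, $1\leq a\leq q^2-1$, be an orthonormal Hermitian basis of the traceless operators on site $i$, and put
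$$\omega_i=(q^2-1)^{-1/2}\sum_aX_a^{(i)}\otimes X_a^{(i)}\in\End(H)^{\otimes2},\qquad\omega=\sum_i\omega_i .$$
The $\omega_i$ are orthonormal, and $M_e\omega_i=\omega_i$ for $i\notin e$. For $e=\{i,j\}$, definition (\ref{theta}) gives $\ip{\omega_i+\omega_j}{M_e\omega_i}=\theta$. Thus each pair contributes $2\gamma/(n-1)$ to $\ip{\omega}{L\omega}$, and the total is $n\gamma$.

The $\Gamma$-invariant vectors are spanned by $I\otimes I$ and $\sum_XX\otimes X$, where $X$ runs over an orthonormal Hermitian basis of all traceless operators. The projection of $\omega$ onto them has squared norm $n^2(q^2-1)/(q^{2n}-1)$. Therefore
$$g_n\leq\frac n2\,\Delta_{n,2}\leq\gamma\Big(1-\frac{n(q^2-1)}{q^{2n}-1}\Big)^{-1}=\gamma+o(1).$$

On the other hand, (\ref{gram}) gives $\|\sum_iQ_i\|\leq1+32n2^{-n}$ in every nontrivial irreducible representation. By (\ref{recursion}) with $m=1$, we get $g_n\geq(1-2^{6-n})g_{n-1}$ for $n\geq7$. So the sequence $g_n/\prod_{j=7}^n(1-2^{6-j})$ is nondecreasing and bounded. It is positive by Lemma \ref{gate}, and the product has a positive limit. The result follows.
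\end{proof}

The condition $Q_iv=0$ says that the function $h\mapsto\rho(h)v$ integrates to zero on every left coset of $\Gamma_{[n]\setminus\{i\}}$. It is the analogue of the zero-sum condition in \cite{HHC}. We show next that it makes the loss in (\ref{recursion}) quadratic in $m/n$. The proof uses an approximate form of the Efron--Stein decomposition \cite{ES}.

\begin{lem}\label{zero}
Let $2\leq m\leq n/100$, and let $v$ be a unit vector with $Q_iv=0$ for all $i\in[n]$. Then $\E_{|T|=m}\|Q_Tv\|^2\leq2(m/n)^2$.
\end{lem}
\begin{proof}
Let $\mathcal F$ be the family of subsets of $[n]$ of size at most $m$, so that $|\mathcal F|\leq(100\mathrm{e})^{n/100}\leq2^{0.09n}$. For $T\in\mathcal F$, define the self-adjoint operator
$$D_T=\sum_{S\subseteq T}(-1)^{|T\setminus S|}Q_S,\qquad\text{so that}\qquad Q_T=\sum_{S\subseteq T}D_S .$$
Expand $D_SD_T$ and replace each product $Q_{S'}Q_{T'}$ by $Q_{S'\cap T'}$. By inclusion--exclusion, the result is $D_T$ if $S=T$ and $0$ otherwise. There are at most $4^m$ products, so Corollary \ref{overlap} gives
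$$\|D_SD_T-\delta_{S,T}D_T\|\leq\xi,\qquad\text{where }\xi=4^m\cdot8\cdot2^{2m-n}\leq8\cdot2^{-0.96n}.$$

Put $a_S=\ip{v}{D_Sv}$. Then $a_S\geq\|D_Sv\|^2-\xi\geq-\xi$, and
$$0\leq\Big\|v-\sum_{S\in\mathcal F}D_Sv\Big\|^2\leq1-\sum_{S\in\mathcal F}a_S+|\mathcal F|^2\xi .$$
Since $n\geq200$, it follows that $\sum_S\max\{a_S,0\}\leq1+2|\mathcal F|^2\xi\leq2$. The hypothesis gives $a_S=0$ for $|S|\leq1$. A set of size at least $2$ lies in a uniform $m$-subset with probability at most $(m/n)^2$. Therefore
$$\E_{|T|=m}\|Q_Tv\|^2=\sum_{S\in\mathcal F}\Pr(S\subseteq T)\,a_S\leq2(m/n)^2,$$
as required.
\end{proof}

For a nontrivial irreducible representation $\rho$ of $\Gamma$, define
$$\alpha(\rho)=\|Q_1M_{\{1,2\}}Q_1\|+\|Q_2M_{\{1,2\}}Q_1\| .$$
The permutations of the sites belong to $\Gamma$, so neither norm changes if $(1,2)$ is replaced by another ordered pair. The main result of this section reduces the study of $g(\rho)$ to that of $\alpha(\rho)$ and of a smaller circuit.

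\begin{thm}\label{reduction}
Let $n\geq200$ and $m=\lfloor n/100\rfloor$. Every nontrivial irreducible representation $\rho$ of $\Gamma$ satisfies
$$g(\rho)\geq\min\{1-\alpha(\rho),\ 1.005\,g_{n-m}\}-\frac{10}{\sqrt n}.$$
\end{thm}
\begin{proof}
Let $W\subseteq V_\rho$ be the sum of the ranges of $Q_1,\ldots,Q_n$. We bound the blocks of $L$ with respect to $V_\rho=W\oplus W^\perp$.

Let $v\in W^\perp$, and put $x=m/n\in[1/150,1/100]$. By (\ref{recursion}) and Lemma \ref{zero},
\begin{equation}\label{block1}
\ip{v}{Lv}\geq\frac{1-2x^2}{1-x}\,g_{n-m}\|v\|^2\geq1.005\,g_{n-m}\|v\|^2 .
\end{equation}

Next let $u=\sum_iu_i\in W$ with $u_i=Q_iu_i$. For $e=\{i,j\}$ put $u_e=u_i+u_j$. Since $M_e$ fixes $u_k$ for $k\notin e$, we have $(I-M_e)u=(I-M_e)u_e$, and so
$$\ip{u}{(I-M_e)u}=\ip{u_e}{(I-M_e)u_e}\geq\big(1-32\cdot2^{-n}-\alpha(\rho)\big)\big(\|u_i\|^2+\|u_j\|^2\big).$$
Sum over $e$, and use (\ref{gram}) together with $\alpha(\rho)\leq2$ and $n\geq200$. This gives
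\begin{equation}\label{block2}
\ip{u}{Lu}\geq\big(1-\alpha(\rho)-n^{-1/2}\big)\|u\|^2 .
\end{equation}

Finally, $(I-M_e)u_e$ lies in the range of $Q_e$, because $u_e$ does and $M_e$ commutes with $Q_e$. Lemma \ref{zero} for sets of size $2$ gives $\sum_e\|Q_ev\|^2\leq4\|v\|^2$. By (\ref{gram}), we have $\sum_e\|u_e\|^2\leq2(n-1)\sum_i\|u_i\|^2\leq4(n-1)\|u\|^2$. Hence, by the Cauchy--Schwarz inequality,
\begin{equation}\label{block3}
|\ip{v}{Lu}|\leq\frac2{n-1}\sum_e\|Q_ev\|\,\|u_e\|\leq\frac{8}{\sqrt{n-1}}\|u\|\|v\|\leq\frac9{\sqrt n}\|u\|\|v\| .
\end{equation}
The theorem follows from (\ref{block1}), (\ref{block2}), (\ref{block3}) and $2\|u\|\|v\|\leq\|u+v\|^2$.
\end{proof}

\section{The second eigenvalues of all-to-all circuits}\label{s-4}

It remains to estimate $\alpha(\rho)$. Corollary \ref{high} handles large degrees. For bounded degrees we are led to the one-site excitations considered by Brown and Viola \cite{BV}, and we need the following inequality. Let $J_r$ be the projection onto the vectors of $\s^{\otimes r}$ that are fixed by the conjugation action of $\U(q)$.

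\begin{lem}\label{tensor}
For every contraction $\Phi$ of $\s$ and every $r\geq1$, we have
$$\|J_r\Phi^{\otimes r}J_r\|\leq\frac{\|\Phi\|_\HS^2}{q^2-1}.$$
The inequality is strict if $r\geq3$ and $\Phi$ is neither zero nor an isometry.
\end{lem}
\begin{proof}
As $J_1=0$, we may assume that $r\geq2$. The polar decomposition gives
$$|\ip{y}{\Phi^{\otimes r}x}|^2\leq\ip{x}{|\Phi|^{\otimes r}x}\,\ip{y}{|\Phi^*|^{\otimes r}y}.$$
So it suffices to bound $\ip{x}{B^{\otimes r}x}$, where $0\leq B\leq I$ and $x$ is an invariant unit vector. For an operator $A$ on $\s$, let $A_i$ denote $A$ acting on the $i$-th factor. Since $\s$ is irreducible, Schur's lemma gives $\ip{x}{A_ix}=\tr A/(q^2-1)$. For $i\neq j$ we therefore have
$$\ip{x}{B^{\otimes r}x}\leq\ip{x}{B_iB_jx}=\frac{\tr B^2}{q^2-1}-\frac12\|(B_i-B_j)x\|^2 ,$$
which proves the inequality.

Suppose that $r\geq3$ and $\ip{x}{B^{\otimes r}x}=\tr B^2/(q^2-1)$. Then $B_ix=B_jx$ for all $i,j$. As $x$ is invariant, the same holds for every $\U(q)$-conjugate $B'$ of $B$. Thus
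$$B_1B'_1x=B_1B'_2x=B'_2B_3x=B_3B'_1x=B'_1B_1x .$$
So $\|[B,B']\|_\HS^2=(q^2-1)\|[B,B']_1x\|^2=0$, and the conjugates of $B$ commute with each other. The connected group $\U(q)$ permutes their finitely many joint eigenspaces, and hence preserves each of them. By irreducibility $B=\beta I$ for a scalar $\beta$. The assumed equality becomes $\beta^r=\beta^2$, so $B=0$ or $B=I$. This proves the strict inequality.
\end{proof}

\begin{lem}\label{alpha}
\begin{enumerate}[(i)]
\item For every $\varepsilon>0$ there is $r_0$, independent of $n$, such that $\alpha(\rho)\leq\varepsilon$ whenever $\deg\rho>r_0$.
\item In case (L), $\limsup_{n\to\infty}\sup_{\deg\rho\geq1}\alpha(\rho)\leq\theta$.
\item In case (L) with $\theta>0$, $\limsup_{n\to\infty}\sup_{\deg\rho\geq3}\alpha(\rho)<\theta$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{gate}, there is $k$ such that $\|\sigma(\mu)\|\leq\varepsilon/4$ for all balanced irreducible $\sigma$ of degree greater than $k$. Then
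$$\alpha(\rho)\leq2\|M_{\{1,2\}}Q_1\|\leq\varepsilon/2+2\|R_kQ_1\|,$$
and (i) follows from Corollary \ref{high}.

Now assume (L), and put
$$\theta_r=\E_\mu\big(\|J_r\Phi_U^{\otimes r}J_r\|+\|J_r\Psi_U^{\otimes r}J_r\|\big).$$
If $\Phi_U$ or $\Psi_U$ is an isometry, then $U$ conjugates $\Mat_q\otimes I$ onto itself or onto $I\otimes\Mat_q$, so $U$ is not entangling. Lemma \ref{tensor} therefore gives $\theta_r\leq\theta$ for all $r$, and $\theta_r<\theta$ if $r\geq3$ and $\theta>0$. In view of (i), both (ii) and (iii) will follow once we show, for each fixed $r\geq1$, that
\begin{equation}\label{fixed}
\alpha(\rho)\leq\theta_r+o(1)\qquad\text{when }\deg\rho=r .
\end{equation}
Here and below, $o(1)$ refers to $n\to\infty$ and depends only on $q$ and $r$.

We use the approximate orthogonality of permutation operators, as in \cite{BHH}. Embed $V_\rho$ in $\End(H^{\otimes r})=\mathcal E^{\otimes n}$, where $\mathcal E=\Mat_q^{\otimes r}$ carries the normalized Hilbert--Schmidt inner product. Regard $\pi\in S_r$ as a permutation operator in $\mathcal E$. These are unit vectors, and $|\ip{\pi}{\pi'}|\leq1/q$ for $\pi\neq\pi'$. By Schur--Weyl duality, a unit vector $u=Q_1u$ of $V_\rho$ has the form
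$$u=\sum_{\pi\in S_r}x_\pi\pi\otimes\pi^{\otimes(n-1)},\qquad x_\pi\in\mathcal E,$$
and then $\sum_\pi\|x_\pi\|^2=1+o(1)$.

Fix $\pi$ and $j\leq r$. Consider the operators $X\pi^{\otimes n}$, where $X$ acts as the identity on the $j$-th copy of $H$. They form a subrepresentation isomorphic to $\Ad^{\otimes(r-1)}$, which is orthogonal to $V_\rho$ because $\deg\rho=r$. In particular, $u$ is orthogonal to $y\pi\otimes\pi^{\otimes(n-1)}$ whenever $y\in\mathcal E$ has the identity as its $j$-th factor. This gives $|\ip{y}{x_\pi}|\leq o(1)\|y\|$ for all such $y$. As $j$ is arbitrary, $x_\pi$ is within $o(1)$ of its projection $\bar x_\pi$ onto $\s^{\otimes r}$.

A unit vector $u'=Q_2u'$ of $V_\rho$ has the same description, with coefficients $x'_\pi$ at site $2$. In $\ip{u'}{M_{\{1,2\}}u}$, a term indexed by two different permutations receives a factor at most $q^{-(n-2)}$ from the sites $3,\ldots,n$. Also, $M_{\{1,2\}}$ commutes with right multiplication by $\pi\otimes\pi$. Therefore
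$$\ip{u'}{M_{\{1,2\}}u}=\sum_\pi\ip{I\otimes\bar x'_\pi}{M_{\{1,2\}}(\bar x_\pi\otimes I)}+o(1)=\sum_\pi\ip{\bar x'_\pi}{\E_\mu\Psi_U^{\otimes r}\,\bar x_\pi}+o(1).$$
Local invariance gives $\E_\mu\Psi_U^{\otimes r}=\E_\mu J_r\Psi_U^{\otimes r}J_r$. Hence
$$\|Q_2M_{\{1,2\}}Q_1\|\leq\E_\mu\|J_r\Psi_U^{\otimes r}J_r\|+o(1).$$
Taking $u'=Q_1u'$ instead gives the same bound for $\|Q_1M_{\{1,2\}}Q_1\|$ with $\Phi_U$ in place of $\Psi_U$. This proves (\ref{fixed}).
\end{proof}

We can now prove the main result of the paper.

\begin{thm}\label{main}
Let $q\geq2$, let $\mu$ be an admissible gate distribution, and let $\theta$ and $\gamma$ be given by (\ref{theta}).
\begin{enumerate}[(i)]
\item If $\theta>0$, there are $t_0$ and $n_0$, depending only on $\mu$, such that
$$\Delta_{n,t}=\Delta_{n,t_0}=\Delta_n\qquad\text{for all }n\geq n_0\text{ and all }t\geq t_0 .$$
\item In case (L) with $\theta>0$, statement (i) holds with $t_0=2$.
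\item In case (L), $\sup_{t\geq2}|n\Delta_{n,t}-2\gamma|\to0$ as $n\to\infty$.
\end{enumerate}
Moreover, $\theta>0$ always holds in case (D), and also whenever $q=2$.
\end{thm}
\begin{proof}
Recall from Lemma \ref{limit} that $g_n\to g$ with $0<g\leq\gamma=1-\theta$. Suppose that $\theta>0$. By Lemma \ref{alpha}, there are $t_0$ and $\theta'<\theta$ such that, for large $n$, we have $\alpha(\rho)\leq\theta'$ whenever $\deg\rho>t_0$. In case (L) we can take $t_0=2$. Theorem \ref{reduction} gives
\begin{equation}\label{isolated}
\liminf_{n\to\infty}\ \inf_{\deg\rho>t_0}g(\rho)\ \geq\ \min\{1-\theta',\,1.005\,g\}\ >\ g .
\end{equation}
So for all large $n$, the infimum of $g(\rho)$ over degrees above $t_0$ exceeds $g_n$. The value $g_n$ is then attained at one of the finitely many $\rho$ of degree at most $t_0$, that is, $\Delta_{n,t_0}=\Delta_n$. Since $\Delta_{n,t}$ is nonincreasing in $t$, this proves (i) and (ii).

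In case (L), Theorem \ref{reduction} and Lemma \ref{alpha}(ii) give $g\geq\min\{\gamma,1.005\,g\}$. As $g>0$, this forces $g=\gamma$. For all $t\geq2$ we now have
$$2g_n\leq n\Delta_{n,t}\leq n\Delta_{n,2}\leq2\gamma+o(1)$$
by Lemma \ref{limit}, and (iii) follows.

The function $U\mapsto\|\Phi_U\|_\HS^2$ is real analytic and is nonzero at the identity. So it is positive almost everywhere, and $\theta>0$ in case (D). Finally, if $\Phi_U=\Psi_U=0$, then the normalized entries of $U$ form a pure state of four sites whose two-site marginals are all maximally mixed. Higuchi and Sudbery \cite{HS} proved that no such state of four qubits exists. Hence $\theta>0$ when $q=2$.
\end{proof}

Table \ref{tab} lists three examples. In the last two, the gate is applied in a random orientation and is multiplied on both sides by independent Haar random elements of $K$. For Haar gates, $U(X\otimes I)U^*$ is isotropic among the traceless matrices when $X\in\s$, so each of the two terms in (\ref{theta}) contributes $(q^2-1)/(q^4-1)$. Each of CNOT and iSWAP sends one of the three Pauli matrices on a site to a one-site Pauli matrix, and the other two to two-site Pauli matrices.

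\begin{table}[ht]
\centering
\caption{Circuits with $\Delta_{n,t}=\Delta_{n,2}$ for all $t\geq2$ when $n$ is large.}\label{tab}
\medskip
\renewcommand\arraystretch{1.2}
\begin{tabular}{lll}
\hline
Gate & $\theta$ & $\lim_{n\to\infty}n\Delta_n$\\
\hline
Haar on $\U(q^2)$ & $2/(q^2+1)$ & $2(q^2-1)/(q^2+1)$\\
CNOT ($q=2$) & $1/3$ & $4/3$\\
iSWAP ($q=2$) & $1/3$ & $4/3$\\
\hline
\end{tabular}
\end{table}

\begin{remark}
The proof of Lemma \ref{gate} shows that $M_e\geq-(1-\delta)I$, with $\delta>0$ independent of $n$ and $t$. So for large $n$, the number $1-\Delta_{n,t}$ is also the operator norm of the difference between the $t$-th moment operators of one step and of Haar measure on $\Gamma$, for every $t\geq2$.
\end{remark}

For Haar gates, the known reduction of the second moment (cf.\ \cite{HL,MH,Zn}) now gives the exact gap at every order. We include its short proof.

\begin{cor}\label{haar}
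Let $\mu$ be the Haar measure on $\U(q^2)$. Let $B_n=(b_{jk})$ be the tridiagonal matrix of order $n-1$ with
$$b_{jj}=j(n-j),\qquad b_{j,j\pm1}=-\frac{q}{q^2+1}\,j(n-j).$$
There is $n_0(q)$ such that $\Delta_{n,t}=\lambda_{\min}(B_n)\big/\binom n2$ for all $n\geq n_0(q)$ and all $t\geq2$. For $q=2$ this value is $(6/5+o(1))/n$.
\end{cor}
\begin{proof}
By Theorem \ref{main}, we may take $t=2$. Here $M_e=P_e$. The operator $(n-1)L$ commutes with each $P_{\{i\}}$, and it is at least $n-1$ on the kernel of $P_{\{i\}}$. The common range of the $P_{\{i\}}$ has the basis $\{F_S\mid S\subseteq[n]\}$, where $F_S$ swaps the two copies of every site in $S$. The invariant vectors are spanned by $F_\emptyset$ and $F_{[n]}$. If $|e\cap S|\neq1$, then $P_eF_S=F_S$. Otherwise, projection onto the two invariants of $\Gamma_e$ gives
$$P_eF_S=\frac q{q^2+1}\big(F_{S\cup e}+F_{S\setminus e}\big).$$

Thus, modulo the invariant vectors, $(n-1)L$ is represented by a matrix with nonpositive off-diagonal entries, whose row $S$ lists the coefficients of $(n-1)LF_S$. The partition of the sets $S$ by cardinality is equitable, with quotient matrix $B_n$. A positive eigenvector of $B_n$ for $\lambda_{\min}(B_n)$ lifts to a positive eigenvector of the larger matrix. By the Perron--Frobenius theorem, the two matrices have the same least eigenvalue. Since $\lambda_{\min}(B_n)\leq b_{11}=n-1$, the result follows.
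\end{proof}

\section{Further research}\label{s-5}

Our argument is asymptotic in $n$, so for each $q$ it leaves finitely many sizes undecided.

\begin{prob}
For Haar gates, which pairs $(n,q)$ satisfy $\Delta_n<\Delta_{n,2}$?
\end{prob}

If $\theta=0$, which requires $q\geq3$, then Theorem \ref{main}(iii) still gives the leading term of the gap. However, the strict inequality (\ref{isolated}) is no longer available, and lower order terms have to be compared.

\begin{prob}
In case (L) with $\theta=0$, is the gap attained at a bounded order?
\end{prob}

The decay of $\|\sigma(\mu)\|$ in Lemma \ref{gate} fails when $\mu$ has finite support, so finite gate sets are outside the scope of our proof.

\begin{prob}
Let $\mu$ be uniform on a finite universal set of gates with algebraic entries. Does $n\Delta_n$ converge, and is its limit equal to $\inf_t\lim_{n\to\infty}n\Delta_{n,t}$?
\end{prob}

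\begin{thebibliography}{99}
\small
\bibitem{ABC} J. Allen, D. Belkin, B.K. Clark, Conditional $t$-independent spectral gap for random quantum circuits and implications for $t$-design depths, arXiv:2411.13739.
\bibitem{BH} T. Baer, J. Haah, Random unitary circuits with constant spectral gap, arXiv:2607.20919.
\bibitem{BHH} F.G.S.L. Brand\~ao, A.W. Harrow, M. Horodecki, Local random quantum circuits are approximate polynomial-designs, Comm. Math. Phys. 346 (2016) 397--434.
\bibitem{BLP} P. Br\"and\'en, J. Leake, I. Pak, Lower bounds for contingency tables via Lorentzian polynomials, Israel J. Math. 253 (2023) 43--90.
\bibitem{BV} W.G. Brown, L. Viola, Convergence rates for arbitrary statistical moments of random quantum circuits, Phys. Rev. Lett. 104 (2010) 250501.
\bibitem{BB} J.-L. Brylinski, R. Brylinski, Universal quantum gates, in: Mathematics of Quantum Computation, Chapman \& Hall/CRC, 2002.
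\bibitem{CLR} P. Caputo, T.M. Liggett, T. Richthammer, Proof of Aldous' spectral gap conjecture, J. Amer. Math. Soc. 23 (2010) 831--851.
\bibitem{Chen} C.-F. Chen, J. Haah, J. Haferkamp, Y. Liu, T. Metger, X. Tan, Incompressibility and spectral gaps of random circuits, arXiv:2406.07478.
\bibitem{CT} F. Chung, J. Tobin, The spectral gap of graphs arising from substring reversals, Electron. J. Combin. 24(3) (2017) \#P3.4.
\bibitem{Den} A.E. Deneris, P. Bermejo, P. Braccia, L. Cincio, M. Cerezo, Exact spectral gaps of random one-dimensional quantum circuits, arXiv:2408.11201.
\bibitem{DF} Z. Dong, X. Fan, Spectral gaps and slow modes of Pauli rotations and random quantum circuits, arXiv:2609.40164.
\bibitem{ES} B. Efron, C. Stein, The jackknife estimate of variance, Ann. Statist. 9 (1981) 586--596.
\bibitem{HLT} J. Haah, Y. Liu, X. Tan, Efficient approximate unitary designs from random Pauli rotations, arXiv:2402.05239.
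\bibitem{HH} J. Haferkamp, N. Hunter-Jones, Improved spectral gaps for random quantum circuits: large local dimensions and all-to-all interactions, Phys. Rev. A 104 (2021) 022417.
\bibitem{HL} A.W. Harrow, R.A. Low, Random quantum circuits are approximate 2-designs, Comm. Math. Phys. 291 (2009) 257--302.
\bibitem{HS} A. Higuchi, A. Sudbery, How entangled can two couples get?, Phys. Lett. A 273 (2000) 213--217.
\bibitem{HHC} X. Huang, Q. Huang, S.M. Cioab\u{a}, The second eigenvalue of some normal Cayley graphs of highly transitive groups, Electron. J. Combin. 26(2) (2019) \#P2.44; arXiv:1808.01118.
\bibitem{HMMS} J. Huh, J.P. Matherne, K. M\'esz\'aros, A. St.~Dizier, Logarithmic concavity of Schur and related polynomials, Trans. Amer. Math. Soc. 375 (2022) 4411--4427.
\bibitem{LZ} Y. Liang, H. Zhu, iSWAP maximises the second-moment spectral gap in random quantum circuits, arXiv:2607.29551.
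\bibitem{Maslen} D.K. Maslen, The eigenvalues of Kac's master equation, Math. Z. 243 (2003) 291--331.
\bibitem{MH} S. Mittal, N. Hunter-Jones, Local random quantum circuits form approximate designs on arbitrary architectures, arXiv:2310.19355.
\bibitem{Zn} M. \v{Z}nidari\v{c}, Exact convergence times for generation of random bipartite entanglement, Phys. Rev. A 78 (2008) 032324.
\end{thebibliography}
\end{document}
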